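\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,paralist,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{setting}{Setting}
\newtheorem{algo}{Algorithm}
\newtheorem{eg}{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
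\newcommand{\io}[2]{\begin{center}\fbox{\parbox{0.92\textwidth}{\textbf{Input:} #1\\ \textbf{Output:} #2}}\end{center}}

\title[Deciding whether an equation comes from geometry]{Deciding whether a second order linear differential equation comes from geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}

\begin{abstract}
We give an algorithm that decides whether an equation
\[ \frac{d^2Y}{dt^2}+r_1\frac{dY}{dt}+r_2Y=0,\qquad r_1,r_2\in\Qb(t), \]
comes from geometry, that is, whether its irreducible factors occur in Picard--Fuchs equations. For equations of any order, we decide whether the factors occur in Picard--Fuchs equations of families of curves. No bound on the dimension or genus of the family is given in advance.

We also prove that, over a fixed number field, there are only finitely many irreducible equations of these kinds with given order, singular points and denominators of exponents, up to gauge equivalence. Both results follow from a computable bound for the degree of the trace field of the monodromy group. As a consequence, one can decide whether an irreducible operator is the minimal telescoper of an algebraic function.
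\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The parameterized Picard--Vessiot (PPV) theory of \cite{CS} describes the Galois group of a one-parameter family of linear differential equations by differential equations in the parameter $t$. Arreche \cite{Ar} computes these groups for second order equations. His main step is creative telescoping: for certain functions $\eta(x,t)$, he finds the operator $\cL$ in $\partial_t$ of least order such that $\cL\eta$ is an $x$-derivative. When $\eta$ is algebraic, $\cL$ is the Picard--Fuchs operator of a family of abelian integrals. The Legendre family is worked out in \cite{Ar}, and algorithms for arbitrary algebraic $\eta$ are given in \cite{Ma,CKS}.

We consider the opposite direction: given $\cL$, is it a Picard--Fuchs operator? This is an inverse problem for creative telescoping, of the type raised in \cite[\S8]{CK}. It is also an old question in arithmetic geometry. Picard--Fuchs operators are Fuchsian, have rational exponents, and have nilpotent $p$-curvature for almost all $p$ \cite{Ka}. The Bombieri--Dwork conjecture predicts a converse (see \cite{An}), and another conjectural characterization is proposed in \cite{KS}. Both conjectures are open in order two. Both involve infinitely many primes, so neither would by itself be a decision procedure. Already for four singular points, the question is the geometric form of Dwork's accessory parameter problem \cite{Be,Za}.

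\subsection{This work}
For $\cL\in\Qb(t)[\partial_t]$, let $V_\cL:=\Qb(t)[\partial_t]/\Qb(t)[\partial_t]\cL$. Two operators are \emph{gauge equivalent} if these modules are isomorphic. Irreducibility will always mean irreducibility over $\Qb(t)$.

\begin{defn}
An irreducible operator $\cL$ is \emph{geometric} if $V_\cL\otimes\C(t)$ is a direct summand of the Gauss--Manin connection $H^i_\dR(Z/\C(t))$, for some $i$ and some smooth projective $Z$ over $\C(t)$. It is \emph{abelian} if one can take $i=1$. As in \cite{An}, an arbitrary operator is geometric (or abelian) if all its irreducible factors are.
\end{defn}

Varieties and curves over $\C(t)$ or $\Qb(t)$ need not be geometrically connected. The irreducible abelian operators are those whose solutions are linear combinations of periods of abelian integrals.

\begin{thm}\label{main1}
There is an algorithm that decides whether a given operator of order two in $\Qb(t)[\partial_t]$ is geometric. There is an algorithm that decides whether a given operator of any order is abelian. When the answer is yes, both algorithms return a smooth projective curve $\cC$ over $\Qb(t)$ such that every irreducible factor of the operator occurs in $H^1_\dR(\cC)$.
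\end{thm}

Let $k$ be a number field, $\Sigma\subset\mathbb{P}^1(\Qb)$ a finite set, and $n,e\geq1$. Let $\mathrm{Op}(k,\Sigma,n,e)$ be the set of irreducible Fuchsian operators of order $n$ in $k(t)[\partial_t]$ whose exponents lie in $\frac1e\Z$ and whose local monodromy outside $\Sigma$ is trivial.

\begin{thm}\label{main2}
The abelian operators in $\mathrm{Op}(k,\Sigma,n,e)$ form finitely many gauge equivalence classes. From $(k,\Sigma,n,e)$ one can compute a single smooth projective curve $\cC$ over $\Qb(t)$ such that all of them occur in $H^1_\dR(\cC)$. For $n\leq2$, the same holds for the geometric operators.
\end{thm}

Theorem~\ref{main2} fails with $\Qb$ in place of $k$. The torsion characters of the fundamental group of one elliptic curve give infinitely many second order equations with dihedral monodromy and the same four singular points. Examples with infinite monodromy are constructed in \cite{LL,YZ}. Thus the theorem is a non-abelian analogue of the finiteness of the rational torsion of a Jacobian.

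The equations with finite monodromy are geometric, and they can be recognized by classical algorithms \cite{BD,Ko}. We know of no earlier procedure for recognizing geometric equations in general. Faltings \cite{Fa1} and Deligne \cite{D3} proved finiteness theorems for geometric local systems of bounded rank \emph{over $\Z$}. The $p$-adic finiteness theorems of \cite{KYZ,LY} likewise fix the coefficient field. But an operator of order two may first appear in a family of very large genus, because the field $F$ generated by the traces of its monodromy may have very large degree. Our main task is to bound $[F:\Q]$ (Theorem~\ref{bound}).

The proof has three parts. First, a prime $p$ of good reduction for the singular points is also one for the unknown family, unless $F$ contains most of $\Q(\zeta_p)$. Second, at a prime of good reduction the equation is a periodic point of a $p$-adic dynamical system. We bound its period, and so the order of Frobenius on $F$, by a fixed power of $p$. Third, this bound prevents $F$ from containing most of $\Q(\zeta_q)$ for all the smaller primes $q$. Hence there is a small good prime, and a count of local systems modulo that prime finishes the proof.

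Several ingredients are borrowed. The model for the whole argument is the bound on torsion by reduction modulo primes, as in \cite{BD}. The dynamical system is the Higgs--de Rham flow of Lan, Sheng and Zuo \cite{LSZ,LSYZ}; its periodicity for rigid and geometric connections at almost all primes is studied in \cite{EG,KS}. Lemma~\ref{scheme} follows Simpson \cite{Si} and Corlette--Simpson \cite{CoS}. Lemma~\ref{dyn} is a version of known bounds in $p$-adic dynamics \cite{Fak}. The final count is the argument of Fouvry, Kowalski and Michel \cite{FKM}.

\subsection{Organization}
In \S\ref{prelim} we state the results that we use from Hodge theory and from the theory of good reduction. In \S\ref{trace} we bound the trace field. In \S\ref{algs} we give the algorithms and prove them correct, which establishes Theorems~\ref{main1} and~\ref{main2}. In \S\ref{concl} we return to telescopers and PPV groups, and indicate what remains open.

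\section{Preliminaries}\label{prelim}

We regard $\Qb$ as a subfield of $\C$. For a smooth curve $X$ with completion $\bar X$ and boundary $D$, put $\chi(X):=\deg\Omega^1_{\bar X}(\log D)$. A \emph{log connection} is a vector bundle on $\bar X$ with a connection having logarithmic poles along $D$. In characteristic zero, a regular singular connection with unipotent local monodromy has a unique \emph{canonical extension} to a log connection with nilpotent residues, and this has degree zero.

A log connection of degree zero over a field is \emph{stable} if, over the algebraic closure, all its nonzero horizontal subsheaves of smaller rank have negative degree. A nonzero horizontal map between stable log connections is an isomorphism.

\subsection{Variations of Hodge structure}
Let $U$ be a smooth connected complex curve.

\begin{thm}[Deligne {\cite[4.2.6, 4.4.3]{D1}, \cite[1.13]{D3}}]\label{hodge}
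Let $f:Z\to U$ be smooth and projective.
\begin{enumerate}
\item $R^if_*\Q$ is semisimple. Each irreducible summand of $R^if_*\C$ underlies a polarizable complex variation of Hodge structure, unique up to a shift of the indices. The variation $R^if_*\C$ is a direct sum of shifts of these.
\item Taking first cohomology is an anti-equivalence between abelian schemes over $U$ and polarizable integral variations of type $\{(1,0),(0,1)\}$.
\end{enumerate}
\end{thm}

\begin{thm}[Schwarz lemma and Arakelov inequality; see \cite{Fa1,D3}]\label{arak}
Suppose that $\chi(U)>0$, and let $A$ be an abelian scheme over $U$ of relative dimension $g$.
\begin{enumerate}
\item Along a loop of hyperbolic length $l$, the eigenvalues of the monodromy of $H^1(A,\C)$ have absolute value at most $\exp(l)$.
\item If the local monodromy is unipotent, the extended Hodge line bundle $\omega_A$ has degree at most $g\chi(U)/2$.
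\end{enumerate}
\end{thm}

\subsection{Good reduction}\label{goodred}
Let $p\geq5$ be a prime, $W:=W(\bar\F_p)$, $K:=W[1/p]$, and let $\Fr$ be the Frobenius automorphism of $W$. Let $\bar\cX$ be a smooth projective curve over $\Z_p$ with geometrically connected fibres, and let $\cX$ be the complement of a finite \'etale divisor.

\begin{thm}[Grothendieck {\cite[XIII, \S2]{SGA}}]\label{sp}
The group $\pi_1(\cX_W)$ is the tame fundamental group of $\cX_{\bar\F_p}$. The map $\pi_1(\cX_{\bar K})\to\pi_1(\cX_W)$ is surjective, and is an isomorphism on maximal prime-to-$p$ quotients.
\end{thm}

We use the N\'eron--Ogg--Shafarevich criterion \cite{ST}, \cite[7.4]{BLR} in the following form. The \emph{$J$-part} of a module on which a field $E$ acts is the summand where $E$ acts through the embedding $J$.

\begin{lem}\label{nos}
Let $A$ be an abelian variety over a discretely valued field of residue characteristic different from $\ell$, with an action up to isogeny of a number field $E$. If inertia acts trivially on the $J$-part of $H^1(A,\Qb_\ell)$ for one $J:E\to\Qb_\ell$, then $A$ has good reduction.
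\end{lem}

Indeed, the inertia invariants of the rational Tate module $V_\ell A$ are an extension of the Tate modules of the abelian and toric parts of the reduction. Both are free over $E\otimes\Q_\ell$, so the rank of the invariants can be read off from one $J$.

\subsection{Fontaine--Faltings modules}\label{ff}
We refer to \cite[\S II]{Fa2}, \cite{LSZ,LSYZ,LYZ} for the following constructions. Let $R$ be $W$ or a finite flat local $\Z_p$-algebra. Let $M$ be a log connection on $\bar\cX_R$ with a subbundle $\Fil M$. Choose locally a logarithmic lift $\phi$ of Frobenius on $\bar\cX$, and extend it $R$-linearly. Since $p$ divides $d\phi$, the modules $\phi^*(M+p^{-1}\Fil M)$ carry log connections. Taylor's formula glues them to a log connection $\Phi(M)$, whose formation commutes with change of $R$.

Let $R=\Z_p$ or $W$, and let $H:=M/pM$. The connection induces a Higgs field $\theta$ on $\gr H:=\Fil H\oplus H/\Fil H$, mapping the first summand to the second. The reduction of $\Phi(M)$ depends only on $(\gr H,\theta)$, and we denote it by $\Phi(H)$. It is locally $\phi^*\gr H$, with connection $\nabla^{\mathrm{can}}+\frac{d\phi}{p}\phi^*\theta$ and with unipotent gluing maps of the form $1+h\phi^*\theta$. In particular:
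\begin{equation}\label{cartier}
\parbox{0.82\textwidth}{A $\theta$-stable subsheaf of $\gr H$ of rank $r$ and degree $d$ gives a horizontal subsheaf of $\Phi(H)$ of rank $r$ and degree $pd$.}
\end{equation}

A \emph{Fontaine--Faltings module} is a pair $(M,\Fil M)$ over $W$ with an isomorphism $\Phi(\Fr^*M)\simeq M$. A \emph{$p$-torsion} one is a pair $(H,\Fil H)$ over $\bar\F_p$ with an isomorphism $\Phi(\Fr^*H)\simeq H$. Using lifts of the absolute Frobenius, one makes the same definitions on any smooth proper $W$-scheme with a relative normal crossings divisor.

\begin{thm}[Faltings {\cite[2.6*, II(i), 6.2]{Fa2}}, Faltings--Chai {\cite[IV--VI]{FC}}; see also \cite{LYZ}]\label{faltings}\hfill
\begin{enumerate}
\item There is an exact, rank-preserving, contravariant functor $\mathbb{D}$ from $p$-torsion Fontaine--Faltings modules to \'etale $\F_p$-local systems on the complement of the divisor in the generic fibre. It commutes with pullback.
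\item The moduli scheme $S/W$ of principally polarized abelian schemes of dimension $g$ with level $3$ structure has a smooth compactification $\bar S$ with simple normal crossings boundary. The first de Rham cohomology of the universal abelian scheme extends to a Fontaine--Faltings module $\cH$ on $\bar S$ with nilpotent residues. The crystalline comparison identifies $\mathbb{D}(\cH/p\cH)$ with the $p$-torsion of the universal abelian scheme.
\item A positive power of $\det\Fil\cH$ is globally generated. The Kodaira--Spencer map identifies the logarithmic tangent bundle of $\bar S$ with a direct summand of $\mathcal{H}om(\Fil\cH,\cH/\Fil\cH)$.
\end{enumerate}
\end{thm}

\section{A bound for the trace field}\label{trace}

For a connection $V$ on a complex curve $X$, we write $\rho$ for the monodromy representation of $\Gamma:=\pi_1(X(\C))$, we put $a(\gamma):=\mathrm{tr}\,\rho(\gamma)$, and we call $F:=\Q(a(\Gamma))\subset\C$ the \emph{trace field}. We begin with a standard construction, keeping track of the auxiliary field $E$.

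\begin{lem}\label{scheme}
Let $V$ be irreducible of rank $n$. Suppose that, over a dense open subset of $X$, it is a summand of $H^i_\dR$ of a smooth projective family, and that $i=1$ or $n\leq2$. Then $F$ is a number field, the $a(\gamma)$ are algebraic integers, and the following hold.
\begin{enumerate}
\item There are a CM field $E$, with $F\subseteq E\subset\C$ and $[E:F]\leq4n$, and an abelian scheme $A/X$ with an action of $\cO_E$, such that $H^1(A,\Q)\otimes_E\C\simeq\rho$. In particular, $V$ is a summand of $H^1_\dR(A)$, and $\dim A\leq2n^2[F:\Q]$.
\item If $F$ is unramified at a given odd prime $p$, then $E$ can be chosen unramified at $p$.
\item Up to $E$-linear isogeny, $A$ is determined by the character $a$ and the ranks of the Hodge filtration on the $\sigma$-parts of $H^1_\dR(A)$, for $\sigma:E\to\C$.
\end{enumerate}
\end{lem}

\begin{proof}
The first assertions hold because $\rho$ is a summand of a representation defined over $\Z$. Every Galois conjugate of $\rho$ is a summand too, so it underlies a polarizable complex variation. This variation has at most two Hodge types, and they are adjacent. For $i=1$ this follows from Theorem~\ref{hodge}(1), and for $n\leq2$ from irreducibility and Griffiths transversality. The polarizations give $\overline{\sigma a(\gamma)}=\sigma a(\gamma^{-1})$ for all $\sigma$, so $F$ is totally real or CM. Let $F^+$ be its maximal totally real subfield.

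The $F$-span of $\rho(\Gamma)$ is a central simple algebra of degree $n$. By weak approximation, there is a totally real extension $E_0/F^+$ of degree $2n$ in which any prescribed finite set of primes is inert. We prescribe the primes below those where the algebra ramifies and, for (2), the primes above $p$. Then $E:=E_0F(\sqrt{-1})$ has local degrees over $F$ divisible by $n$ at the ramified primes, so it splits the algebra. Thus $\rho$ comes from an $E$-local system $\mathbb{V}$.

For one $\sigma$ in each pair of conjugate embeddings of $E$, shift the variation on $\mathbb{V}_\sigma$ so that its types lie in $\{(1,0),(0,1)\}$. Give $\mathbb{V}_{\bar\sigma}$ the conjugate variation. This makes $\mathbb{V}$ a rational variation of weight one. Consider the $\Q$-vector space of flat alternating forms $\psi$ with $\psi(cv,w)=\psi(v,\bar cw)$ for $c\in E$. By Schur's lemma, its real points are the sums of real multiples of the polarizations of the $\mathbb{V}_\sigma\oplus\mathbb{V}_{\bar\sigma}$. So the polarizations form a nonempty open subset, and one of them is rational. The irreducible constituents of $\mathbb{V}$ over $\Q$ occur in the cohomology of the given family, so $\mathbb{V}$ contains an invariant $\cO_E$-lattice. Theorem~\ref{hodge}(2) gives $A$ over an open subset of $X$, and $A$ extends to $X$ by Lemma~\ref{nos}. Part (3) follows from the uniqueness in Theorem~\ref{hodge}(1).
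\end{proof}

In particular, \emph{an operator of order at most two is geometric if and only if it is abelian.}

\begin{setting}
For the rest of this section we fix the following data.
\begin{enumerate}
\item $k\subset\C$ is a number field, and $X/k$ is a geometrically connected finite \'etale cover of the affine $t$-line with at least two points removed. We put $\chi:=\chi(X)>0$.
\item $V$ is an absolutely irreducible connection of rank $n$ on $X$, \emph{defined over $k$}. It has unipotent local monodromy, and $V_\C$ satisfies the hypotheses of Lemma~\ref{scheme}.
\item A constant is \emph{computable} if it can be computed from $(k,X,n)$, without reference to $V$.
\end{enumerate}
\end{setting}

\begin{thm}[Trace field bound]\label{bound}
There is a computable $d_0$ such that $[F:\Q]\leq d_0$.
\end{thm}

\subsection{Primes of good reduction}
For an embedding $j:F\to\Qb_\ell$, let $\rho_j$ be the $\ell$-adic local system on $X_\C$ with character $j\circ a$. It is the $J$-part of $H^1(A,\Qb_\ell)$, for any extension $J$ of $j$ to $E$. The group $\mathrm{Aut}(\C/k)$ acts by conjugation on objects over $X_\C$.

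\begin{lem}[Conjugation Lemma]\label{conj}
For $\tau\in\mathrm{Aut}(\C/k)$, the $E$-local system $H^1({}^\tau\!A,\Q)$ has character $\tau^{-1}\circ a$. Consequently, ${}^\tau\!\rho_j\simeq\rho_j$ if and only if $\tau$ is the identity on $F$.
\end{lem}

\begin{proof}
Let $a'$ be the character in question. The part of $H^1_\dR({}^\tau\!A)$ on which $E$ acts through $\tau$ is ${}^\tau V_\C$, and this is isomorphic to $V_\C$ because $V$ is defined over $k$. Comparing monodromy gives $\tau\circ a'=a$. The local system ${}^\tau\!\rho_j$ is the $J$-part of $H^1({}^\tau\!A,\Qb_\ell)$, so its character is $J\circ a'$. This equals $j\circ a$ exactly when $a'=a$.
\end{proof}

\begin{lem}\label{disc}
There are a computable $b$ and a nonzero $\delta\in\cO_F$, all of whose conjugates have absolute value at most $b$, such that $\rho$ is absolutely irreducible modulo every prime not dividing $\delta$.
\end{lem}

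\begin{proof}
On the punctured line, the hyperbolic metric is at most $2|dt|$ divided by the distance to the punctures. Together with Schreier's generators for a subgroup of finite index, this gives a computable bound for the lengths of a set of generators of $\Gamma$. By Burnside's theorem there are words $w_1,\dots,w_{n^2}$ of length less than $n^2$ in these generators whose images are a basis of the matrix algebra. Put $\delta:=\det(a(w_rw_s))$. Modulo a prime not dividing $\delta$, these images are still a basis. Theorem~\ref{arak}(1), applied to $A$, bounds the conjugates of $\delta$.
\end{proof}

\begin{defn}
Fix a model of $(\bar X,D)$, smooth and projective with \'etale boundary, over $\cO_k$ with finitely many primes inverted. A prime $p$ is \emph{admissible} if $p>\max(b,3)$, $p$ splits completely in $k$, and no prime above $p$ has been inverted. An admissible prime is \emph{favourable} if $[F(\zeta_p):F]>n$.
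\end{defn}

Admissibility does not depend on $V$. All large admissible primes are favourable, but we do not yet know how large. Any identification of $\C$ with an algebraic closure of the field $K$ of \S\ref{goodred} sends $k$ into $\Q_p$, and so gives a model $\cX\subset\bar\cX$ over $\Z_p$. Let $\xi$ be the generic point of the special fibre of $\cX_W$.

\begin{prop}\label{descent}
Let $p$ be favourable. Then $F$ is unramified at $p$. Choose $E$ and $A$ as in Lemma~\ref{scheme}, with $E$ unramified at $p$. For a suitable identification $\C=\bar K$, there is an abelian scheme $B$ over $X_K$, with an action of $\cO_E$, such that:
\begin{enumerate}
\item $B_\C$ is $E$-linearly isogenous to $A$;
\item $B$ has good reduction at $\xi$;
\item $B[\fp]$ is absolutely irreducible on $X_\C$, where $\fp$ is the prime given by $E\subset K$.
\end{enumerate}
\end{prop}

\begin{proof}
By Chebotarev's theorem, there are infinitely many primes $\lambda$ of $F$ whose norm has order greater than $n$ modulo $p$. Choose one such that $\rho$ can be realized over $\cO_{F,\lambda}$, and let $j:F\to\Qb_\ell$ induce $\lambda$. The profinite group $\mathrm{GL}_n(\cO_{F,\lambda})$ has order prime to $p$. So, for any identification $\C=\bar K$, Theorem~\ref{sp} extends $\rho_j$ to a local system $\rho_j^\circ$ on $\cX_W$. Hence $\Gal(\C/K)$ fixes the class of $\rho_j$, and $F\subset K$ by Lemma~\ref{conj}. The identification was arbitrary, so $F$ is unramified at $p$.

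If every prime of $F$ above $p$ divided $\delta$, then $p$ would divide $\delta$, and taking norms would give $p\leq b$. We can therefore choose the identification so that $\delta$ is a unit of $W$. Then (3) will follow from (1).

The scheme $A$ and its endomorphisms are defined over a finite Galois extension $K'/K$. By Schur's lemma, the $J$-part of $H^1(A,\Qb_\ell)$ on $X_{K'}$ is the twist of $\rho_j^\circ$ by a character of $\Gal(\C/K')$. This character occurs in the cohomology of the fibre of $A$ at a point of $\cX(W)$, so it has finite order by the semistable reduction theorem. Enlarge $K'$ to make it trivial. By Lemma~\ref{nos}, $A$ now has good reduction $\bar A$ over the residue field $\kappa$ of $\xi$. Since $\rho_j^\circ$ is irreducible as a representation of $\Gal(\bar\kappa/\kappa)$, we have
\begin{equation}\label{end}
\End_E(\bar A)\otimes\Q=E.
\end{equation}

Let $\tau\in\Gal(\C/K)$. All embeddings of $E$ land in $K$, so $\tau$ fixes them. By Lemma~\ref{conj} and Lemma~\ref{scheme}(3), ${}^\tau\!A$ is $E$-linearly isogenous to $A$. Enlarge $K'$ so that all these isogenies are defined over it, and put $G:=\Gal(K'/K)$. As $G$ acts trivially on $\kappa$, the reduction of ${}^\tau\!A$ is canonically $\bar A$. By \eqref{end} and the injectivity of reduction on homomorphisms, there is a unique $E$-linear quasi-isogeny $u_\tau:{}^\tau\!A\to A$ which reduces to the identity.

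By uniqueness, the $u_\tau$ satisfy the cocycle condition. So $A$ descends, up to isogeny and with its $E$-action, to an abelian variety $B$ over $K(X)$: take the image of the idempotent $|G|^{-1}\sum u_\tau$ on the Weil restriction of $A$ (see \cite[\S8]{Ri}). An element $\iota$ of the inertia group at $\xi$, with image $\tau\in G$, acts on $V_\ell B=V_\ell A$ by $P\mapsto u_\tau(\iota P)$. This reduces to the identity on $V_\ell\bar A$, so $B$ has good reduction at $\xi$. After an isogeny $\cO_E$ acts on $B$, and $B$ extends to $X_K$ because its monodromy is unramified there.
\end{proof}

The next result is a case, over an unramified base, of the extension theorems in \cite[V.6]{FC}. Those theorems need restrictions in mixed characteristic, so we give a proof.

\begin{prop}\label{extend}
Let $B$ be an abelian scheme over $X_K$ with unipotent local monodromy and good reduction at $\xi$. The canonical extension of $H^1_\dR(B)$ is the generic fibre of a Fontaine--Faltings module $M$ on $\bar\cX_W$ with $\mathbb{D}(M/pM)=B[p]$, compatibly with the endomorphisms of $B$.
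\end{prop}

\begin{proof}
Reflexive sheaves on the regular surface $\bar\cX_W$ are locally free. Let $M$ be the vector bundle with the given generic fibre whose stalk at $\xi$ is the de Rham cohomology of the N\'eron model. It is a log connection. Let $\Fil M$ be the saturation of the Hodge filtration, which is a locally free sheaf. We must show that $\Fil M$ is a subbundle, and that the crystalline Frobenius and comparison isomorphism at $\xi$ extend over the whole curve. These structures are functorial at $\xi$. So the assertions pass to direct factors of $B$, and they descend along Galois covers that are \'etale over $\cX_W$.

By Zarhin's trick, we may thus assume that $B$ is principally polarized, of dimension $g$ say. We may also pass to a cover on which $B$ has a level $3$ structure. By purity and Abhyankar's lemma, this cover is \'etale over $\cX_W$ and has a smooth compactification with \'etale boundary. We obtain a rational map $\alpha:\bar\cX_W\dashrightarrow\bar S$. It is defined outside finitely many closed points of the special fibre, and $M=\alpha^*\cH$ where it is defined. By Theorem~\ref{faltings}, it suffices to show that $\alpha$ is a morphism.

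The restriction of $\alpha$ to the special fibre extends to a morphism $\alpha_0$. Let $x$ be a closed point, with completed local ring $R=W[[z]]$, where the boundary is contained in $z=0$. Let $R'$ be the $p$-adic completion of $R[1/z]$. Near $\alpha_0(x)$, trivialize $\cH$ and choose \'etale coordinates $u_s$ such that the $du_s/u_s$ are a basis of the logarithmic differentials. Write $\alpha_0^*u_s$ as $z^{m_s}$ times a unit. Lifting these units gives a lift $\beta:\mathrm{Spec}\,R\to\bar S$ of $\alpha_0$, with
\[ w_s:=\alpha^*u_s/\beta^*u_s\in1+pR_{(p)}. \]
Over $R'$, Taylor's formula gives a horizontal isomorphism
\begin{equation}\label{taylor}
\varepsilon:M\to\beta^*\cH,\qquad\alpha^*h\mapsto\sum_I\frac{(\log w)^I}{I!}\,\beta^*\bigl(\nabla(u\partial_u)^Ih\bigr),
\end{equation}
which is the identity modulo $p$.

\emph{The map $\varepsilon$ is an isomorphism over $R$.} By Weierstrass preparation, $|w_s-1|\leq|p|^{1/2}$ on some annulus $r\leq|z|<1$. As $p\geq5$, the entries of $\varepsilon$ are bounded analytic functions there. After increasing $r$, so are those of $\varepsilon^{-1}$. The connection $\beta^*\cH$ has a Frobenius structure, so it is solvable at radius one \cite[17.2.1]{Ke}; hence so is $M$. By Christol's transfer theorem \cite[13.7.1]{Ke}, a solvable log connection on the open unit disc with nilpotent residue has a basis in which $z\,d/dz$ acts by a constant nilpotent matrix. In such bases, a horizontal map over an annulus is constant. So the entries of $\varepsilon^{\pm1}$, in bases over $R$, involve no negative powers of $z$. They lie in $R'$, and hence in $R$.

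\emph{$\Fil M$ is a subbundle at $x$.} Choose a section $\vartheta$ of $(\det\Fil\cH)^m$ that does not vanish at $\alpha_0(x)$. By normality, $\alpha^*\vartheta$ extends to a section of $(\det\Fil M)^m$. Its image in $(\bigwedge^gM)^{\otimes m}$ reduces modulo $p$, under $\varepsilon$, to $\alpha_0^*\vartheta$, and so is nonzero at $x$. Hence $\det\Fil M\to\bigwedge^gM$ is nonzero at $x$.

\emph{The map $\alpha$ is defined at $x$.} Suppose that $w_s=1+p^\mu v_s$ for all $s$, with $\mu\geq1$ and $v_s\in R'$. The subbundles $\varepsilon(\Fil M)$ and $\beta^*\Fil\cH$ then agree modulo $p^\mu$. Their difference modulo $p^{\mu+1}$ is a homomorphism $\alpha_0^*\Fil\cH\to\alpha_0^*(\cH/\Fil\cH)$ over $R/p$. By \eqref{taylor}, it is the Kodaira--Spencer image of $\sum v_su_s\partial_{u_s}$. By Theorem~\ref{faltings}(3), the reductions of the $v_s$ lie in $R/p$. We can therefore modify $\beta$ so that $w_s\equiv1\pmod{p^{\mu+1}}$. In the limit we obtain a morphism $\beta$ that agrees with $\alpha$ over $R'$, as required.
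\end{proof}

\subsection{The order of Frobenius}

\begin{lem}\label{dyn}
Let $p$ be odd, and let $\Psi$ be a self-map of $(p\Z_p)^\nu$ given by power series with coefficients in $\Z_p$. Every periodic point of $\Psi$ has period at most $p^{\nu^2+\nu}$.
\end{lem}

\begin{proof}
The map $\Theta(u):=p^{-1}\Psi(pu)$ has components in the Tate algebra $\Z_p\langle u\rangle$, and is affine modulo $p$. The affine self-maps of $\F_p^\nu$ form a monoid with $p^{\nu^2+\nu}$ elements. So $\Theta^m$ is idempotent modulo $p$ for some $1\leq m\leq p^{\nu^2+\nu}$. Let $\Lambda$ be the lattice of functions on a periodic orbit obtained by restricting $\Z_p\langle u\rangle$. Composition with $\Theta^m$ is an automorphism $T$ of $\Lambda$ of finite order, and $T^2\equiv T\pmod p$. Thus $T\equiv1\pmod p$, and $T=1$ by Minkowski's lemma. Since $\Lambda$ separates points, $\Theta^m$ fixes the orbit pointwise.
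\end{proof}

\begin{prop}\label{period}
There is a computable $c$ with the following property. For every favourable $p$, with $F\subset K$ as in Proposition~\ref{descent}, some power $\Fr^f$ with $1\leq f\leq p^c$ is the identity on $F$.
\end{prop}

\begin{proof}
Let $M$ be the module attached to $B$ by Proposition~\ref{extend}. As $E$ is unramified at $p$, $M$ is the direct sum of its $\sigma$-parts, for $\sigma:\cO_E\to W$. Let $M_i$ be the part belonging to $\Fr^i|_E$, and let $H_i:=M_i/pM_i$. These have rank $n$ and degree zero, and they depend only on $i$ modulo the residue degree $h$ of $\fp$. We have $\Phi(\Fr^*M_i)\simeq M_{i+1}$. Over $\C$, the monodromy of $M_i$ has character $\Fr^i\circ a$. It therefore suffices to find $f\leq p^c$ with $M_f\simeq M_0$.

\emph{Step 1: The $H_i$ are stable.} For a horizontal subsheaf $N\subseteq H_i$, the subsheaf $\gr N\subseteq\gr H_i$ is $\theta$-stable. By \eqref{cartier}, it gives a horizontal subsheaf $N^+\subseteq H_{i+1}$ of the same rank and of degree $p\deg N$. Degrees of subsheaves of the finitely many $H_i$ are bounded above, so iteration shows that $\deg N\leq0$. By \eqref{cartier} again, all $\theta$-stable subsheaves of $\gr H_i$ have degree at most zero.

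Suppose that $\deg N=0$ and $0<\mathrm{rk}\,N<n$. Then $N$, $N^+$, $N^{++},\dots$ and their associated graded sheaves are subbundles, since otherwise their saturations would have positive degree. They are all defined over one finite field, over which each $H_i$ has finitely many subbundles of degree zero. So the sequence is eventually periodic. We obtain a multiple $m$ of $h$ and subbundles $N_i\subset H_i$, for $i\in\Z/m$, with $N_{i+1}=N_i^+$. Their sum is a proper nonzero Fontaine--Faltings submodule of
\[ \bigoplus_{i\in\Z/m}H_i=(M/\fp M)\otimes_{\cO_E/\fp}\F_{p^m}, \]
and it is stable under $\F_{p^m}$. Applying $\mathbb{D}$ shows that $B[\fp]\otimes_{\cO_E/\fp}\F_{p^m}$ is reducible. This contradicts Proposition~\ref{descent}(3). Thus each $H_i$ is stable. By \eqref{cartier}, every nonzero $\theta$-stable subsheaf of $\gr H_i$ of smaller rank has negative degree.

\emph{Step 2: The filtrations are intrinsic, and the $M_i$ are defined over $\Z_p$.} If $\Fil M_i=M_i$, we replace this filtration by zero, which does not change $\Phi(M_i)$ up to isomorphism. Subsheaves of $H_i/\Fil H_i$ are $\theta$-stable, so they have degree at most zero. If $Q$ is a nonzero quotient bundle of $\Fil H_i$, the kernel of $\gr H_i\to Q$ is nonzero and $\theta$-stable, so $\deg Q>0$. Hence $\Fil H_i$ is the part of the Harder--Narasimhan filtration of $H_i$ with positive slopes, and
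\begin{equation}\label{nohom}
\Hom(\Fil H_i,H_i/\Fil H_i)=0.
\end{equation}
By semicontinuity, the same description of the filtration holds on the generic fibre of $M_i$.

Since $V$ is defined over $\Q_p$, the generic fibres of $\Fr^*M_0$ and $M_0$ are isomorphic. Scale an isomorphism so that it is integral and nonzero modulo $p$. By stability it is then an isomorphism $\Fr^*M_0\simeq M_0$. Lang's theorem, applied to the sections of ample twists of $M_0$, shows that $M_0$ descends to $\Z_p$. Its filtration descends too, being intrinsic. By induction we may regard all the $M_i$ as log connections over $\Z_p$, with
\[ M_{i+1}=\Phi(M_i),\qquad H_{i+1}=\Phi(H_i). \]
Each term of either sequence is determined by the preceding one. Isomorphism over $W$ implies isomorphism over $\Z_p$, by stability and flat base change for $\Hom$. So both sequences are periodic. Let $f$ and $f_1$ be their least periods; then $f_1$ divides $f$.

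\emph{Step 3: The period modulo $p$.} If two consecutive Harder--Narasimhan slopes of $H_i$ differed by more than $\chi$, the corresponding subbundle would be horizontal and of positive degree. So all slopes lie in $[-n\chi,n\chi]$. Let $L$ be the least power of $\Omega^1(\log D)$ of degree at least $n\chi+2\,\mathrm{genus}(\bar X)$. Then $H_i\otimes L$ is generated by its global sections. The kernel of the evaluation map has slopes in $[-n\deg L,0]$, so it becomes globally generated after twisting by $L^{n+1}$. Hence $H_i\otimes L$ is the cokernel of a matrix of bounded size with entries in $H^0(L^{n+1})$. The connections on a given bundle $H_i$ form a torsor under $H^0(\mathcal{E}nd(H_i)\otimes\Omega^1(\log D))$, whose dimension is also bounded. All these bounds are computable and independent of $p$. Counting over $\F_p$ gives $f_1\leq p^{c_1}$ with $c_1$ computable.

\emph{Step 4: The period over $\Z_p$.} Let $s\in\Z/f_1$. The only horizontal endomorphisms of $H_s$ are the scalars, so by Schlessinger's criterion the log connection $H_s$ has a universal deformation ring $R_s$. Its tangent space is the first de Rham cohomology of $\mathcal{E}nd(H_s)$, which has dimension at most $\nu:=n^2\chi+2$ by Riemann--Roch and duality. Write $R_s$ as a quotient of $\Z_p[[T_1,\dots,T_\nu]]$. For $i\equiv s\pmod{f_1}$, the isomorphism class of $M_i$ determines, and is determined by, a $\Z_p$-point $y_i\in(p\Z_p)^\nu$ of $R_s$.

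Let $R_s'$ be the image of $R_s$ in a finite product of copies of $\Z_p$ under these points. It is a finite flat local $\Z_p$-algebra. By \eqref{nohom}, the Quot scheme of the universal deformation over $R_s'$ is unramified at the point $\Fil H_s$. So this subbundle lifts, uniquely, over a closed subscheme of $\mathrm{Spec}\,R_s'$. That subscheme contains every $y_i$, and hence is all of $\mathrm{Spec}\,R_s'$.

We can therefore apply $\Phi$ over $R_s'$. The result is a deformation of $H_{s+1}$, and its classifying homomorphism $R_{s+1}\to R_s'$ takes $y_i$ to $y_{i+1}$. Lift this homomorphism to power series, and compose the lifts for $s=0,\dots,f_1-1$. We obtain a map $\Psi$ as in Lemma~\ref{dyn}, for which $y_0$ has exact period $f/f_1$. Thus $f\leq p^{c_1+\nu^2+\nu}$.
\end{proof}

\subsection{A small favourable prime}

\begin{prop}\label{small}
The least favourable prime is bounded by a computable constant.
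\end{prop}

\begin{proof}
Let $p$ be this prime, let $f\leq p^c$ be given by Proposition~\ref{period}, and put $m:=n!f$. Let $q<p$ be admissible. It is not favourable, so $\Gal(F(\zeta_q)/F)$ has order at most $n$. This group contains the restriction of $\Fr^f$, which sends $\zeta_q$ to $\zeta_q^{p^f}$. Therefore $p^m\equiv1\pmod q$.

Fix a divisor $r$ of $m$, and consider the primes $q<p$ modulo which $p$ has order $r$. They divide $p^r-1$, so there are at most $r\log_2p$ of them. They are congruent to $1$ modulo $r$, so there are at most $p/r$ of them. The smaller of these two bounds is at most $\sqrt{p\log_2p}$. Since $m\leq n!p^c$, the divisor bound shows that $m$ has $O(p^{1/5})$ divisors, with a computable constant. So there are $O(p^{3/4})$ admissible primes below $p$.

On the other hand, the effective Chebotarev theorem \cite{LO} gives at least $c'p/\log p$ admissible primes below $p$ when $p>p_1$, where $c'>0$ and $p_1$ are computable. The two estimates bound $p$.
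\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound} (cf.\ \cite{FKM})]
Let $p$ be the least favourable prime, and take $B$ and $f$ as above. Let $Q$ be the least power of $p^f$ with $\sqrt Q\geq4(n^2\chi+1)$. By Propositions~\ref{period} and~\ref{small}, $Q$ has a computable bound.

Fix $\ell\neq p$ and an isomorphism $\Qb_\ell\simeq\C$. The $[F:\Q]$ local systems $\rho_j$ are irreducible and pairwise non-isomorphic. They occur in the cohomology of $B$, which is unramified on $\cX_W$ by purity. By Theorem~\ref{sp}, they give pairwise non-isomorphic irreducible tame sheaves on $\cX_{\bar\F_p}$. Lemma~\ref{conj}, applied to an extension of $\Fr^f$ to $\C$, shows that each of them is a Weil sheaf on $\cX_{\F_Q}$. Over a larger finite field, each is a constant twist of a summand of the cohomology of the reduction of $B$, by Schur's lemma. We may therefore scale the Weil structures to be pure of weight zero.

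Let $v_j\in\C^{\cX(\F_Q)}$ be $Q^{-1/2}$ times the trace function of $\rho_j$. The group $H^2_c(\rho_j\otimes\rho_{j'}^\vee)$ is $\Qb_\ell(-1)$ if $j=j'$, and is zero otherwise. By the Euler characteristic formula for tame sheaves, $H^1_c$ has dimension at most $n^2\chi+1$, and by \cite[3.3.4]{D2} its weights are at most one. The trace formula gives
\[ \bigl|\,\|v_j\|^2-1\bigr|\leq\tfrac14,\qquad|\langle v_j,v_{j'}\rangle|\leq\tfrac14\quad(j\neq j'). \]
So the open balls of radius $\frac12$ about the $v_j$ are disjoint, and they lie in the ball of radius $2$ about the origin. Comparing volumes gives $[F:\Q]\leq16^{\#\cX(\F_Q)}$.
\end{proof}

\section{Algorithms}\label{algs}

\subsection{Abelian schemes of bounded dimension}
We first make the finiteness theorem of \cite{Fa1} effective. We use the following facts about theta functions \cite{Mu}, \cite[IV, V]{Ig}. A principally polarized abelian variety of dimension $g$ with symplectic level $16$ structure is canonically embedded in $\mathbb{P}^{8^g-1}$ by its theta functions of order $8$. The image is cut out, as a scheme, by Riemann's quadrics. The coefficients of these quadrics are quadratic forms in the theta constants, and so are Siegel modular forms of weight one and level $16$.

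\begin{algo}[Bounded dimension]\label{alg1}\hfill
\io{A curve $X$ as in the Setting of \S\ref{trace}, and $g\geq1$.}{A smooth projective curve $\cC$ over $\Qb(t)$ as in Proposition~\ref{alg1ok}.}
\begin{asparaenum}[\bfseries {Step} 1:]
\item List the connected \'etale covers $Y\to X_{\Qb}$ of degree at most $|\mathrm{Sp}_{2g}(\Z/16)|$. Their number is known from the free group $\Gamma$, so they can be found by search. Carry out Steps 2--4 for each $Y$.
\item Choose a divisor $\Delta$, supported on $\bar Y\setminus Y$, of degree at least $g\chi(Y)/2+2\,\mathrm{genus}(\bar Y)$. Let $P$ be the space of quadratic forms in $8^g$ variables with coefficients in $H^0(\bar Y,\cO(\Delta))$. Let $T$ be the affine space of $(\dim P)$-tuples of elements of $P$, and let $Z\subset T\times Y\times\mathbb{P}^{8^g-1}$ be their common zero scheme.
\item By elimination, compute the constructible set of $s\in T$ for which $Z_s\to Y$ is smooth and surjective of relative dimension $g$. By effective generic flatness, partition this set into irreducible locally closed subvarieties $T_i$ over which $Z$ is flat.
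\item Choose $s_i\in T_i(\Qb)$. Cut the generic fibre of $Z_{s_i}\to Y$ by successive smooth hyperplane sections, to obtain a curve over $\Qb(Y)$.
\item Let $\cC$ be the disjoint union of all these curves, regarded as curves over $\Qb(t)$.
\end{asparaenum}
\end{algo}

\begin{prop}[Algorithm~\ref{alg1} is correct]\label{alg1ok}
Let $V$ be a connection over $\C(t)$. Suppose that its pullback to $X$ is a summand of $H^1_\dR(A)$, where $A/X_\C$ is a principally polarized abelian scheme of dimension $g$ with unipotent local monodromy. Then $V$ is a summand of $H^1_\dR(\cC)\otimes\C(t)$.
\end{prop}

\begin{proof}
Over one of the covers $Y$, the scheme $A$ has a level $16$ structure. Its fibres are then cut out by quadrics whose coefficients are sections of $\omega_A$ on $\bar Y$. By Theorem~\ref{arak}(2), $\omega_A^{-1}(\Delta)$ is globally generated. Multiplying the quadrics by its sections, we find elements of $P$ that cut out every fibre of $A_Y$. Since $A_Y$ is flat over $Y$, they cut out $A_Y$ itself. So $A_Y=Z_s$ for some $i$ and some $s\in T_i(\C)$.

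By the fibrewise criterion for flatness, $Z$ is smooth and proper over $T_i\times Y$. As $T_i(\C)$ is connected, $Z_s\to Y$ and $Z_{s_i}\to Y$ have isomorphic monodromy, and hence isomorphic Gauss--Manin connections. By the Lefschetz hyperplane theorem, $H^1_\dR(Z_{s_i})$ embeds in the cohomology of the curve of Step 4. Finally, $V$ embeds in the direct image of its pullback to $Y$, and $H^1_\dR(\cC)$ is semisimple.
\end{proof}

\subsection{Operators with given singular points}
We now reduce to unipotent local monodromy, using a cover on which no irreducible operator of order $n$ becomes reducible.

\begin{algo}[Given singular points]\label{alg2}\hfill
\io{$k$, $\Sigma$, $n$ and $e$.}{A smooth projective curve $\cC$ over $\Qb(t)$ such that $\cL\in\mathrm{Op}(k,\Sigma,n,e)$ is abelian if and only if $V_\cL$ is a summand of $H^1_\dR(\cC)$.}
\begin{asparaenum}[\bfseries {Step} 1:]
\item Add $\infty$ to $\Sigma$, and let $\Sigma'$ consist of $\Sigma$ and three more points. Put $m:=n^2+2e+6$.
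\item Find by search a connected Galois \'etale cover $X\to\mathbb{P}^1\setminus\Sigma'$, with group the alternating group $\mathfrak{A}_m$, whose ramification index over each point of $\Sigma$ is $e$. Enlarge $k$ so that the cover is defined over $k$.
\item Compute the bound $d_0$ of Theorem~\ref{bound} for $(k,X,n)$.
\item Return the output of Algorithm~\ref{alg1} for $X$ and $g:=16n^2d_0$.
\end{asparaenum}
\end{algo}

\begin{prop}[Algorithm~\ref{alg2} is correct]\label{alg2ok}
Algorithm~\ref{alg2} terminates with the stated output.
\end{prop}

\begin{proof}
The cover exists by the Riemann existence theorem: send the loops around $\Sigma$ to a product of two disjoint $e$-cycles, and two of the three new loops to generators of $\mathfrak{A}_m$.

Let $\cL\in\mathrm{Op}(k,\Sigma,n,e)$ be abelian. The pullback $V$ of $V_\cL$ extends to a connection on $X$, defined over $k$, with unipotent local monodromy. It is semisimple by Clifford's theorem. The group $\mathfrak{A}_m$ acts on $\End(V_\C)$, and the invariants are the scalars. But $\mathfrak{A}_m$ has no nontrivial representation of dimension at most $n^2$. So $\End(V_\C)=\C$, and $V$ is absolutely irreducible.

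By Theorem~\ref{bound} and Lemma~\ref{scheme}, $V_\C$ is a summand of $H^1_\dR(A)$, where $A$ has unipotent local monodromy and dimension at most $2n^2d_0$. Adding constant elliptic curves, we may assume that equality holds. By Zarhin's trick, $(A\times A^\vee)^4$ is principally polarized, and it has dimension $g$. By Proposition~\ref{alg1ok}, $V_\cL$ is a summand of $H^1_\dR(\cC)$ over $\C(t)$. The same then holds over $\Qb(t)$, because horizontal homomorphisms commute with extension of constants. The converse holds by definition.
\end{proof}

Since $H^1_\dR(\cC)$ has finitely many irreducible summands up to isomorphism, this proves Theorem~\ref{main2}. Its last sentence follows from Lemma~\ref{scheme}.

\begin{eg}[Accessory parameters]
Let $P\in k[t]$ be a monic cubic with distinct roots, and consider the operators
\[ \cL_\lambda:=\partial_t\,P\,\partial_t+(t-\lambda) \]
studied in \cite{Be,Za}. The exponents are $(0,0)$ at the roots of $P$ and $(1,1)$ at infinity. A right factor of order one would give a nonzero polynomial solution vanishing at infinity, so $\cL_\lambda$ is irreducible. In the canonical extension of $V_{\cL_\lambda}$, the class of $1$ has a simple zero at infinity and no other zero. So it spans the unique line subbundle of positive degree, and the module determines this section up to a constant. Hence $\lambda$ can be recovered from $V_{\cL_\lambda}$. By Theorem~\ref{main2}, \emph{only finitely many $\lambda\in k$ make $\cL_\lambda$ geometric}. They can be listed by examining the summands of rank two of $H^1_\dR(\cC)$.
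\end{eg}

\subsection{The decision procedure}

\begin{algo}[Decision]\label{alg3}\hfill
\io{A nonzero $\cL\in\Qb(t)[\partial_t]$.}{A smooth projective curve $\cC$ over $\Qb(t)$ such that all irreducible factors of $\cL$ occur in $H^1_\dR(\cC)$, if $\cL$ is abelian; otherwise ``no''.}
\begin{asparaenum}[\bfseries {Step} 1:]
\item Factor $\cL$ into irreducible operators $\cL_i$ \cite[Ch.~4]{vdPS}. If some $\cL_i$ is not Fuchsian or has an irrational exponent, return ``no''.
\item For each $i$, read off $(k,\Sigma,n,e)$ with $\cL_i\in\mathrm{Op}(k,\Sigma,n,e)$. Let $\cC_i$ be the output of Algorithm~\ref{alg2}.
\item Compute the connection $H^1_\dR(\cC_i)$ by reducing differentials of the second kind \cite{Ma}. Compute $\Hom(V_{\cL_i},H^1_\dR(\cC_i))$, which is the space of rational solutions of a linear differential system \cite[Ch.~4]{vdPS}.
\item If one of these spaces is zero, return ``no''. Otherwise return the disjoint union of the $\cC_i$.
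\end{asparaenum}
\end{algo}

\begin{prop}[Algorithm~\ref{alg3} is correct]
Algorithm~\ref{alg3} decides whether $\cL$ is abelian. If $\cL$ has order at most two, it decides whether $\cL$ is geometric.
\end{prop}

\begin{proof}
The conditions in Step 1 are necessary by \cite{Ka}. By Proposition~\ref{alg2ok} and semisimplicity, $\cL_i$ is abelian exactly when the space in Step 3 is nonzero. The last assertion follows from Lemma~\ref{scheme}.
\end{proof}

This proves Theorem~\ref{main1}.

\section{Concluding remarks}\label{concl}

\subsection{Consequences}
Let $\Omega:=\overline{\Q(x,t)}$. The \emph{minimal telescoper} of $\eta\in\Omega$ is the monic operator $\cL\in\overline{\Q(t)}[\partial_t]$ of least order with $\cL\eta\in\partial_x\Omega$. Let $\mathcal{U}$ be a differentially closed $\partial_t$-field containing $\overline{\Q(t)}$. The PPV group of $\partial_xY=\eta$ over $\mathcal{U}(x,\eta)$ is $\{u\in\mathbb{G}_a(\mathcal{U})\mid\cL u=0\}$. This is the first equivalence in the Reduction Lemma of \cite{Ar}, whose proof applies to any $\eta$.

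\begin{thm}
Given a monic irreducible $\cL\in\Qb(t)[\partial_t]$, one can decide whether $\cL$ is the minimal telescoper of an algebraic function $\eta$, and find $\eta$ if it exists. Equivalently, one can decide whether the subgroup of $\mathbb{G}_a$ defined by $\cL$ is the PPV group of an equation $\partial_xY=\eta$ with $\eta$ algebraic.
\end{thm}

\begin{proof}
We show that $\eta$ exists if and only if $\cL$ is abelian. The module $\Omega/\partial_x\Omega$ is the union of the first de Rham cohomologies of smooth affine curves over $\Qb(t)$; the transition maps are injective by a trace argument. By the residue sequence, each irreducible subquotient either occurs in the cohomology of a projective curve or has finite monodromy. In the second case it occurs in the cohomology of a constant elliptic curve over a finite extension of $\Qb(t)$. So if $\eta$ exists, then $\cL$ is abelian.

Conversely, suppose that $V_\cL$ is a summand of $H^1_\dR(\cC)$. The Jacobian of $\cC$ is a quotient of the Jacobian of a geometrically connected curve $\cC'$ over $\Qb(t)$. A nonconstant function $x$ on $\cC'$ gives embeddings
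\[ V_\cL\otimes\overline{\Q(t)}\subseteq H^1_\dR(\cC')\otimes\overline{\Q(t)}\subseteq\Omega/\partial_x\Omega. \]
The image of $1$ is the class of a function $\eta$ with minimal telescoper $\cL$. Once $\eta$ is known to exist, it can be found by enumerating algebraic functions and computing their minimal telescopers.
\end{proof}

\subsection{Improvements}
The algorithms establish decidability, and they are not practical. The bound $d_0$ is very large, and the elimination in Algorithm~\ref{alg1} is far more expensive still. The bound depends on $k$ through the primes that split in it. We do not know whether Theorem~\ref{main2} remains true when $k$ ranges over all number fields of bounded degree.

\subsection{Future directions}
In order at least three there are geometric operators that are not abelian, and we have not shown that these can be recognized. Two points in the proof need weight one. Proposition~\ref{descent} uses the N\'eron--Ogg--Shafarevich criterion to pass from one $\ell$-adic realization to good reduction at $p$. Algorithm~\ref{alg1} uses an algebraic moduli space of abelian varieties. A crystalline substitute for the first would be the natural route to Theorem~\ref{main2} for all geometric operators, including those of Calabi--Yau type.

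\end{document}
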